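\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumitem,fullpage,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\W}{\mathcal{W}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\ct}{\mathrm{ct}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}
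\DeclareMathOperator{\ch}{ch}

\begin{document}
\title{Tautological Generation for the Moduli Spaces of Curves of Genus 9, 14, and 15}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Canning and Larson proved that the rational Chow ring of $\M_g$ is tautological for $g=7,8,9$. We extend their theorem to stable curves: for all $g\leq 9$, the rational Chow ring of $\Mb_g$ is tautological and isomorphic to its cohomology. We also show that the bielliptic locus has nonzero class in the cohomology of $\M_g$ for every $g\geq 14$. Thus the Chow rings of $\M_{14}$ and $\M_{15}$ are not tautological, and $13$ is the only genus above $11$ in which their theorem could still hold.
\end{abstract}
\maketitle

\section{Introduction}
The tautological ring $R^*(\M_g)\subseteq A^*(\M_g)$ is generated by the kappa classes. Its analogue $R^*(\Mb_g)$ is spanned by the push forwards of monomials in kappa and psi classes from the strata of $\Mb_g$. We are concerned with the question of when these subrings exhaust the rational Chow ring. We build on the following answers; see \cite{Lar} for a survey.

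\begin{itemize}[leftmargin=75pt]
\item[($g\leq 6$)] The ring $A^*(\M_g)$ is tautological by work of Mumford, Faber, Izadi, and Penev--Vakil (see the references in \cite{CL}).
\item[($g=7,8,9$)] Canning--Larson \cite{CL} proved that $A^*(\M_g)$ is tautological. In \cite{CL2}, they proved the same for $A^*(\Mb_g)$ when $g\leq 7$.
\item[($g=12$)] Van Zelm \cite{VZ} proved that the class of the bielliptic locus $\B_{12}\subset\M_{12}$ is not tautological. He also showed $A^*(\Mb_g)\neq R^*(\Mb_g)$ for all $g\geq 12$.
\item[($g\geq 16$)] Arena--Canning--Clader--Haburcak--Li--Mok--Tamborini \cite{A} found loci of double covers with nontautological class on $\M_g$.
\end{itemize}

Our first result extends the main theorem of \cite{CL}, in its whole range, to the compactification.

\begin{thm}\label{main}
For $2\leq g\leq 9$, we have $A^*(\Mb_g)=R^*(\Mb_g)$, and the cycle class map $A^*(\Mb_g)\to H^*(\Mb_g,\qq)$ is an isomorphism.
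\end{thm}

\begin{rem}
In particular, $\Mb_9$ has no odd cohomology, and $R^*(\Mb_9)$ satisfies Poincar\'e duality. By \cite[Proposition 3.15]{CL2}, the point count $\#\Mb_9(\mathbb{F}_q)$ is a polynomial in $q$.
\end{rem}

Our second result decides two of the three genera between $12$ and $16$.

\begin{thm}\label{biell}
For every $g\geq 14$, the class of the bielliptic locus $\B_g$ is nonzero in $H^{2g-2}(\M_g,\qq)$. Hence, the Chow rings of $\M_{14}$ and $\M_{15}$ are not tautological.
\end{thm}

The second sentence follows from the first by Looijenga's theorem that $R^{g-1}(\M_g)=0$ \cite{Loo}.

\begin{rem}
We do not treat genus $10$ or $11$, and we are unable to decide genus $13$. The proof of Theorem \ref{biell} comes down to the inequality $(g-1)(g-12)\neq 12$, which fails for $g=13$. This is probably not an accident. Greer--Lian \cite{GL} and Iribar L\'opez \cite{IL} conjectured that the classes of the loci of abelian varieties receiving a degree $d$ map from an elliptic curve are the coefficients of a modular form of weight $2g$. On $\M_g$, such a form would vanish to order two at the cusp, and nonzero forms with this property exist exactly when $g=12$ or $g\geq14$. This suggested Theorem \ref{biell}, but we do not use the conjecture.
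\end{rem}

\subsection{Overview of the proof}

\subsection*{(1) Most strata of $\Mb_9$}
The method of \cite{CL2} is to show that every stratum of $\Mb_g$ has tautological Chow ring. In Section \ref{pointed}, we supply the missing cases in genus at least $3$, mainly by means of plane models. Components of genus $1$ are handled using automorphisms of the dual graph.

\subsection*{(2) The strata where this fails}
The method cannot work for all strata in genus $9$. Curves of geometric genus $2$ with seven nodes are parametrized by a quotient of $\Mb_{2,14}$ that carries a holomorphic $17$-form. In Section \ref{stable}, we avoid computing the Chow groups of such strata. We decompose the diagonal of $\Mb_9$ as in Bloch--Srinivas \cite{BS}, with an error term supported on the bad strata, and compose this decomposition with its transpose. The error term then passes through the intersections of the bad strata with each other. There, the excess class moves it onto strata that we understand.

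\subsection*{(3) The bielliptic locus}
As in \cite{GP,VZ}, the cusp form of weight $12$ detects the class. Instead of degenerating directly to two isomorphic curves, we degenerate to nodal curves of geometric genus $3$. This turns $[\B_g]$ into a class of degree $4$ with twisted coefficients on $\M_3$, in the formalism of \cite{PTY}. In such a low degree, the classes coming from the boundary can be controlled. Section \ref{bsec} thereby reduces Theorem \ref{biell} to the nonvanishing of a Gysin map on $\A_2$, which we prove in Section \ref{gysin} by a calculation with Siegel modular forms.

\subsection{Notations and conventions}
We work over $\cc$, and Chow groups have rational coefficients. We write $\C^n$ for the $n$th fiber power of the universal curve over $\M_g$. For a stack $X$ over $\M_g$, we set $X^{(n)}=X\times_{\M_g}\C^n$. The ring $R^*(\C^n)$ is generated by the kappa classes, the cotangent classes $\psi_i$, and the diagonals $\Delta_{ij}$. These rings are closed under push forward along the projections. A class on an open substack is tautological if it is the restriction of a tautological class.

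\section{Smooth Curves with Marked Points}\label{pointed}
The goal of this section is the following.

\begin{prop}\label{open}
We have $A^*(\M_{g,n})=R^*(\M_{g,n})$ if $g\geq 3$ and $2g+n\leq 18$, or if $g=2$ and $n\leq 11$.
\end{prop}

For $g=2,3,4,5,6$, tautological generation is known when $n\leq 10,11,11,7,5$, respectively \cite[Theorem 1.4]{CL2}. It is also known for $\M_{5,8}$ \cite{Liu}, for $\M_{7,n}$ with $n\leq 3$ \cite{CLP}, and for $\M_8$ and $\M_9$ \cite{CL}. So we must treat $\M_{2,11}$, $\M_{3,12}$, and $g=6,7,8$.

We use that all classes on $\M_{g,n}$ supported on the hyperelliptic locus are tautological for $n\leq 2g+6$ \cite{CL3}. The same holds for the locus of gonality at most $3$ when $g\geq 4$ and $n\leq g+7$ \cite[Lemma 9.9]{CL2}. A class supported on $\Delta_{ij}\subset\C^n$ is $\Delta_{ij}$ times a class from $\C^{n-1}$. By induction on $n$, we may therefore pass freely between $\M_{g,n}$ and $\C^n$.

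\subsection{Plane models}
Let $G$ be the stack of triples $(C,L,V)$, where $L$ is a line bundle of degree $d$ and $V\subseteq H^0(L)$ is a three-dimensional subspace with trivialized determinant. It is proper over $\M_g$ and has expected dimension $3d+g-9$. Let $R^*(G^{(n)})$ be the ring of operational classes generated by $R^*(\C^n)$, the Chern classes of $V$, and the values of $c_1(L)$ at the $n$ points. The next lemma is a form of Faber's argument for Brill--Noether loci \cite{F}.

\begin{lem}\label{vir}
There is a class $[G]^{\vir}\in A_{3d+g-9}(G)$ whose pullback to $G^{(n)}$, capped with any element of $R^*(G^{(n)})$, pushes forward into $R^*(\C^n)$. Where $G$ has the expected dimension, it is Cohen--Macaulay and $[G]^{\vir}$ is its fundamental class.
\end{lem}
\begin{proof}
Let $Z\to G$ parametrize a line in $V$ together with an ordering of the corresponding divisor $D$. This map is a $\pp^2$ bundle followed by a finite flat cover of degree $d!$. The quotient of $V$ by the line gives a two-dimensional subspace $V'$ of the kernel of $H^0(\O_D(D))\to H^1(\O_C)$. Thus, up to a finite gerbe, $Z$ is the zero locus of a section of $V'^\vee\otimes H^1(\O_C)$ on the Grassmann bundle $G(2,H^0(\O_D(D)))$ over $\C^d$.

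Cap the localized top Chern class of this section with the square of the hyperplane class of the $\pp^2$ bundle, push forward to $G$, and divide by $d!$. This defines $[G]^{\vir}$. On $Z^{(n)}$, the hyperplane class and all elements of $R^*(G^{(n)})$ are polynomials in the Chern classes of $V'$ over $R^*(\C^{d+n})$. Pushing forward through the Grassmann bundle proves the first claim. The second holds for $Z$, and hence for $G$ by flatness.
\end{proof}

A curve has a \emph{model of type} $(d;m_1,\dots,m_r)$ if it is the normalization of a plane curve of degree $d$ whose singular points, including the infinitely near ones, have multiplicities $m_1\geq\dots\geq m_r$. We set $e=3d-\sum m_j$.

\begin{lem}\label{plane}
Fix a type of genus $g$ with $e>1$. Let $U\subseteq\M_g$ be open. Suppose that every $g^2_d$ on a curve of $U$ is base point free and birational, with multiplicity sequence lexicographically at most $(m_1,\dots,m_r)$. Then the curves with a model of the given type form a closed subset of $U$. For $n<e$, all classes on $U^{(n)}$ supported over this subset are tautological.
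\end{lem}
\begin{proof}
We may assume $n\geq1$. Let $Y_s\to B\SL_3$ parametrize $s$ successive blowups of the plane $\pp V^\vee$ at points $x_1,\dots,x_s$. Write $H$ for the class of a line and $E_k$ for the total transforms of the exceptional curves. By the blowup formula, the Chow ring of the universal surface is generated over that of its base by $H$ and the $E_k$. Hence, $A^*(Y_s)$ is generated by the Chern classes of $V$ and the values $H(x_j)$ and $E_k(x_j)$ with $k<j$.

Let $X$ parametrize a point of $Y_r$ together with a smooth irreducible curve $C$ of class $\beta=dH-\sum m_jE_j$ with $[C]\in U$. Blowing up marked points one after another identifies $X^{(n)}$ with the analogous stack for $Y_{r+n}$ and the class $\beta-E_{r+1}-\dots-E_{r+n}$. On this last surface, the normal bundle of $C$ has degree $2g-2+e-n$, so it is nonspecial. Then $\O(C)$ has no higher cohomology. Therefore, $X^{(n)}$ is open in a projective bundle over an open substack of $Y_{r+n}$. Adjunction at the first marked point expresses the hyperplane class of this bundle in terms of $\psi_1$ and classes from $Y_{r+n}$. Thus,
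\begin{equation}\label{gens}
A^*(X^{(n)})\text{ is generated by $\psi_1$ and }A^*(Y_{r+n}).
\end{equation}
The same description shows that $X$ is smooth of dimension
\begin{equation}\label{dim}
(2r-8)+(g-1+e)=3d+g-9-\sum(m_j-2).
\end{equation}

Let $X'\to X$ be the finite flat cover that orders each divisor $E_j|_C=q_{j,1}+\dots+q_{j,m_j}$. Put $M=\sum m_j$. We construct $X'$ as a closed substack of $G^{(M)}|_U$, one point at a time. Suppose the $q_{k,l}$ have been chosen for $k<j$, and that the universal curve maps by $f$ to the blowup at $x_1,\dots,x_{j-1}$, with $f^*E_k=\sum_l q_{k,l}$. Choose $q_{j,1}$ freely and set $x_j=f(q_{j,1})$. Once $D=q_{j,1}+\dots+q_{j,l}$ is contained in $f^{-1}(x_j)$, require $q_{j,l+1}$ to lie in the residual scheme to $D$ in $f^{-1}(x_j)$. This scheme is locally defined by two equations. By \cite[Section 9.2]{Ful}, it carries a refinement of the class
\begin{equation}\label{resid}
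f^*[x_j]-D\cdot\bigl(c_1(T_{x_j})-D\bigr),
\end{equation}
where $T_{x_j}$ is the tangent plane of the surface. This refinement is its fundamental class wherever the base is Cohen--Macaulay and the codimension is two.

When $l=m_j$, the divisor $D$ is all of $f^{-1}(x_j)$, because a point of larger multiplicity would contradict the hypothesis on $U$. So $f$ lifts to the next blowup. After the last step, the image of $C$ has arithmetic genus $g$ and is therefore smooth. We have obtained $X'$. In particular, $X'\to U$ is proper, and its image is the locus of curves with a model of the given type.

The $j$th stage adds $m_j$ points and $2(m_j-1)$ equations. By \eqref{dim}, $X'$ has the expected dimension. Hence, so does each intermediate stack near the image of $X'$, and it is Cohen--Macaulay there. It follows that $[X']$ is the pullback of $[G]^{\vir}$ capped with the product of the classes \eqref{resid}. Now $H$ pulls back to $c_1(L)$, each $E_k$ pulls back to a sum of diagonals, and values at $x_j$ are values at $q_{j,1}$. So the classes \eqref{resid} and the generators in \eqref{gens} all come from $R^*(G^{(M+n)})$. Lemma \ref{vir} shows that every class on $X^{(n)}$ has tautological push forward to $U^{(n)}$. This suffices, since proper surjections induce surjections on rational Chow groups.
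\end{proof}

\subsection{Genus $2$ and $3$}
\begin{lem}\label{low}
The Chow rings of $\M_{2,11}$ and $\M_{3,12}$ are tautological.
\end{lem}
\begin{proof}
In genus $2$, let $\iota_i$ act on $\C^{11}$ by the hyperelliptic involution on the $i$th point. The product of all the $\iota_i$ acts trivially on $A^*(\C^{11})$. As $11$ is odd, each simultaneous eigenvector is fixed by some $\iota_i$. It is then pulled back from a $\pp^1$-fibration over $\C^{10}$, so it has the form $\alpha+\psi_i\alpha'$ with $\alpha,\alpha'\in A^*(\C^{10})=R^*(\C^{10})$.

In genus $3$, let $U$ be the locus of smooth plane quartics. The proof of \eqref{gens} applies to the part of $U^{(12)}$ where $\omega_C^{\otimes4}(-\sum p_i)$ is nonspecial. Here $L$ and $V$ are twists of $\omega_C$ and of the Hodge bundle, so the generators are tautological. It remains to consider a subvariety along which $\sum p_i\sim 3K_C$. Choose a smooth variety $T$ mapping onto it by a proper, generically finite map. On $T^{(1)}$, the sections satisfy
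\[[p_{12}]=3\psi-[p_1]-\dots-[p_{11}]+t\qquad\text{for some }t\in A^1(T).\]
Push this forward along the map $T^{(1)}\to U^{(12)}$ given by $p_1,\dots,p_{11}$ and the moving point. The class of the subvariety takes the form $(3\psi_{12}-\sum_i\Delta_{i,12})\alpha+\alpha'$ with $\alpha,\alpha'\in A^*(U^{(11)})$, so it is tautological.
\end{proof}

\subsection{Genus $6$, $7$, and $8$}
\begin{lem}\label{nonbi}
Let $6\leq g\leq 8$, and let $U\subset\M_g$ be the locus of curves that are not hyperelliptic, trigonal, or bielliptic. Then $A^*(U^{(n)})$ is tautological for $n\leq 18-2g$.
\end{lem}
\begin{proof}
We apply Lemma \ref{plane} repeatedly, removing a closed subset from $U$ each time. In genus $6$, we first remove the smooth plane quintics, for which $e=15$. Now no curve of $U$ has a $g^2_5$. By the definition of $U$, every $g^2_6$ is then base point free and birational, with only double points. For this type, $e=2g-2>n$. Every curve of genus $6$ has a $g^2_6$, so that case is complete.

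On the remaining curves, every $g^2_7$ is base point free, hence birational, and its singular points have multiplicity at most $3$. With $t$ triple points, we have $e=2g-9+3t>n$. We remove these types in order of decreasing $t$. Every curve of genus $7$ has a $g^2_7$, so only the curves of genus $8$ without a $g^2_7$ remain in $U$.

By Mukai \cite{Muk1,Muk2}, these curves are exactly the transverse linear sections $\pp W\cap G(2,6)$ with $\dim W=8$, and two sections are isomorphic exactly when they differ by an element of $\SL_6$. The nontransverse $W$ form an irreducible hypersurface in $G(8,15)$, so the transverse ones form an affine variety $\Omega$. The orbits are the fibers of $\Omega\to U$, so they have dimension $56-21=35$. Thus the stabilizers are finite and the action is proper. The coarse space of $X=[\Omega/\SL_6]$ maps bijectively, hence isomorphically, to that of $U$. So $X\to U$ is proper, and $A^*(X)$ is tautological by \cite{CL}.

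Here $n\leq 2$. Off the diagonal, $X^{(n)}$ is open in a Grassmann bundle over an open substack of $[G(2,6)^n/\SL_6]$. Its Chow ring is therefore generated over $A^*(X)$ by the Chern classes of the rank $2$ subbundle $S$ at the marked points. Up to a class from $X$, we have $c_1(S)=-\psi$. On the universal curve, the tangent bundle $T$ of $G(2,6)$ is an extension of $(\wedge^2\cc^6/W)\otimes\det S^\vee$ by $\omega_C^\vee$, so $\ch_2(T)$ is tautological. Finally, $\ch_2(T)=2\ch_2(S)+c_1(S)^2$ up to a class from $B\SL_6$. Hence, $c_2(S)$ is tautological.
\end{proof}

For bielliptic curves we use a degeneration that will return in Section \ref{bsec}. Let $\xi:\M_{g,2m}\to\Mb_{g+m}$ glue $p_{2j-1}$ to $p_{2j}$ for each $j$. Let $\B_{g,2m}\subset\M_{g,2m}$ be the locus where some bielliptic involution exchanges each of these pairs. It is irreducible of codimension $g+m-1$.

\begin{lem}\label{glue}
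Let $g\geq3$.
\begin{enumerate}
\item The pullback under $\xi$ of a class pushed forward from the normalized boundary divisors lies in the ideal generated by the $\psi_i$.
\item We have $\xi^*[\overline{\B}_{g+m}]=c[\B_{g,2m}]+h$ with $c>0$. Here $h$ is a cycle supported on hyperelliptic curves on which at least $m-2$ of the pairs are exchanged by the hyperelliptic involution.
\end{enumerate}
\end{lem}
\begin{proof}
The fiber product of $\xi$ with the normalized boundary consists of one copy of $\M_{g,2m}$ for each node, with excess class $-\psi_{2j-1}-\psi_{2j}$. This gives (1), in Chow and in cohomology.

A curve in $\overline{\B}_{g+m}$ has an involution whose quotient has arithmetic genus $1$. A node maps to a node of the quotient unless it is fixed with its branches exchanged. So, for a curve in the image of $\xi$, either the quotient is smooth and we are on $\B_{g,2m}$, or the quotient is rational with one node and we are on the hyperelliptic locus described in (2). Conversely, $\xi(\B_{g,2m})\subset\overline{\B}_{g+m}$, as one sees by separating the double points of the branch divisor. Since $\B_{g,2m}$ has the expected codimension, its coefficient is positive.
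\end{proof}

\begin{proof}[Proof of Proposition \ref{open}]
By Lemmas \ref{low} and \ref{nonbi}, it remains to treat classes supported on the bielliptic locus for $6\leq g\leq8$ and $1\leq n\leq18-2g$. In these genera, the bielliptic involution is unique. For a set $I$ of $m$ disjoint pairs of markings, let $\B_I\subset\M_{g,n}$ be the locus where the involution exchanges these pairs. Let $\B_I^\circ$ be the open part where it exchanges no others.

Put $k=n-m$. A point of $\B_I^\circ$ consists of a genus $1$ curve $E$ with distinct points $x_1,\dots,x_k$, a line bundle $\Lambda$ of degree $g-1$, vectors $z_i\in\Lambda|_{x_i}$, and a section $s$ of $\Lambda^{\otimes2}$ with $s(x_i)=z_i^2$, subject to open conditions. As $k<2g-2$, this is an open substack of an affine bundle over a vector bundle over the stack of triples $(E,x_i,\Lambda)$.

Write $\Lambda=\O((g-2)x_1+x_0)\otimes T$ with $T$ a one-dimensional vector space. This identifies the last stack with the product of $B\mathbb{G}_m$ and the universal curve over $\M_{1,k}$. Belorousski \cite{Bel} proved that $A^*(\M_{1,j})=\qq$ for $j\leq10$. So $A^*(\B_I^\circ)$ is generated by $t=c_1(T)$ and the divisors $\delta_i=\{x_0=x_i\}$. The psi class at a marking over $x_i$ is $t+\delta_i$, and Grothendieck--Riemann--Roch gives $\lambda_1=(g-1)t+(g-2)\delta_1$. Hence, $t$ and the $\delta_i$ are restrictions of tautological classes. By excision, $A^*(\M_{g,n})$ is generated as an $R^*(\M_{g,n})$-module by $1$ and the $[\B_I]$.

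The class $[\B_I]$ is a pullback of $[\B_{g,2m}]$, and $g+m\leq9$. By \cite{CL} and \cite{Loo}, we have $[\B_{g+m}]=0$ in $A^*(\M_{g+m})$. Lemma \ref{glue} now shows that
\[A^j(\M_{g,n})=R^j(\M_{g,n})+\sum_i\psi_i\cdot A^{j-1}(\M_{g,n})\]
for all $j$. We conclude by induction on $j$.
\end{proof}

\section{Stable Curves of Genus at Most 9}\label{stable}
A stack $Y$ has the \emph{Chow--K\"unneth generation property} (CKgP) if the exterior product $A_*(Y)\otimes A_*(T)\to A_*(Y\times T)$ is surjective for all $T$. This property passes to products, to quotients by finite groups, and from the strata of a stratification to their union \cite[Section 3]{CL2}.

It holds whenever $Y$ is defined over $\overline{\qq}$ and $A_*(Y_\cc)$ is spanned by classes defined over $\overline{\qq}$. Indeed, every finitely generated extension $K$ of $\overline{\qq}$ embeds in $\cc$, and extension of scalars is injective on rational Chow groups. So the same classes span $A_*(Y_K)$ for every extension $K$, and Noetherian induction on $T$ gives the CKgP. In particular, the spaces in Proposition \ref{open} have the CKgP.

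\subsection{The ordinary strata}
\begin{lem}\label{genus1}
Let $\Sigma\subset S_n$ be generated by disjoint transpositions and have at most $10$ orbits. Then $A^*([\M_{1,n}/\Sigma])=\qq$.
\end{lem}
\begin{proof}
The orbits give divisors $D_1,\dots,D_s$ of degree $1$ or $2$. Number them so that $D_1$ has the smallest degree. The classes $D_i-(\deg D_i/\deg D_1)D_1$ define a map to the fiber power $\E^{s-1}$ of the universal elliptic curve. Up to a finite gerbe, this presents $[\M_{1,n}/\Sigma]$ as an open substack of a product of $\pp^1$-fibrations over $\E^{s-1}$, namely the linear systems $|D_i|$ of degree $2$. Since $s\leq10$, the ring $A^*(\E^{s-1})$ is generated by diagonals and zero sections \cite{Bel}. So $A^*([\M_{1,n}/\Sigma])$ is generated by divisors, and $A^1(\M_{1,n})=0$ for all $n$.
\end{proof}

Fix $g\leq9$. We call a stable graph of genus $g$ \emph{special} if it has a vertex of genus $2$ and valence at least $12$, and \emph{ordinary} otherwise. We use two counts. First,
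\begin{equation}\label{euler}
\sum_v(2g_v-2+n_v)\leq16.
\end{equation}
Second, removing a vertex $v$ leaves connected pieces, where the $j$th piece has genus $h_j$ and is attached along $k_j$ half-edges at $v$. A loop counts as a piece with $(h_j,k_j)=(0,2)$. Setting $c_j=h_j+k_j-1$, we have
\begin{equation}\label{cost}
\sum_jc_j=g-g_v\leq 9-g_v.
\end{equation}

\begin{lem}\label{ordinary}
Let $\Lambda$ be an ordinary graph, let $S$ be a set of its edges, and let $\Aut(\Lambda,S)$ be the group of automorphisms preserving $S$. Then $[\M_\Lambda/\Aut(\Lambda,S)]$ has the CKgP, and its Chow group is spanned by push forwards of products of tautological classes on the factors of $\M_\Lambda$.
\end{lem}
\begin{proof}
By Proposition \ref{open}, \eqref{euler}, and \cite{Bel}, every factor of $\M_\Lambda$ has the CKgP and tautological Chow ring, except possibly for a single vertex $v$ of genus $1$ and valence at least $11$. Suppose there is such a vertex.

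Flipping a loop at $v$ preserves $S$. A piece with $(h_j,k_j)=(0,3)$ has two edges that are both in $S$ or both outside $S$, and exchanging them preserves $S$. Let $\Sigma$ be generated by the flips and by one such exchange for each of these pieces. It acts trivially on the other factors of $\M_\Lambda$.

The $j$th piece contributes at most $c_j$ orbits of half-edges at $v$, unless $h_j=0$ and $k_j\geq4$. In that case it contributes $c_j+1$ orbits, and $c_j\geq3$. By \eqref{cost}, there are at most two pieces of this kind, so there are at most $8+2=10$ orbits. Lemma \ref{genus1} gives the claim for $[\M_\Lambda/\Sigma]$, and hence for the further quotient.
\end{proof}

\subsection{The special strata}
Let $Z$ be the disjoint union of the smooth proper stacks $[\Mb_\Gamma/\Aut\Gamma]$ over all special graphs $\Gamma$, and let $\nu:Z\to\Mb_g$ be the gluing map. A correspondence is \emph{decomposable} if it is a sum of exterior products. The composition of a decomposable correspondence with any other, in either order, is decomposable.

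\begin{lem}\label{pairing}
The correspondence $\nu^*\circ\nu_*\in A^*(Z\times Z)$ is decomposable.
\end{lem}
\begin{proof}
By \eqref{euler}, a special graph has exactly one vertex of genus $2$ and valence at least $12$, and its other vertices have $2g_v-2+n_v\leq2$. When a pointed curve of genus $2$ degenerates, the valence of a component of genus $2$ cannot increase. So the curves with ordinary dual graph form a closed substack $Z'\subset Z$. A point of $Z$ is a stable curve with a distinguished set of nodes, so the strata of $Z'$ are as in Lemma \ref{ordinary}. Hence, $Z'$ has the CKgP, and it suffices to show that $\nu^*\circ\nu_*$ is supported on $Z\times Z'$.

By \cite[Appendix A]{GP}, the component of $\nu^*\circ\nu_*$ indexed by $(\Gamma,\Gamma')$ is a linear combination of push forwards of classes
\begin{equation}\label{excess}
\prod_{\{h,h'\}}(-\psi_h-\psi_{h'})\in A^*(\Mb_\Lambda).
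\end{equation}
Here $\Lambda$ is equipped with contractions to $\Gamma$ and $\Gamma'$, and the product is over the edges contracted by neither. If $\Lambda$ is ordinary, then $\Mb_\Lambda$ maps into $Z'$.

Suppose instead that $\Lambda$ has a vertex $w$ of genus $2$ and valence $m\geq12$, with $\ell$ loops. Every piece other than a loop has $k_j\leq\frac32c_j$. So \eqref{cost} gives $m\leq2\ell+\frac32(7-\ell)$, that is, $\ell\geq2m-21$. In both $\Gamma$ and $\Gamma'$, the image of $w$ is the large vertex, which again has genus $2$. Thus no loop at $w$ is contracted, and \eqref{excess} is divisible by a tautological class of codimension $\ell$ on $\Mb_{2,m}$.

By Graber--Vakil's Theorem $\star$ \cite{GV}, a tautological class of codimension $\ell$ in genus $2$ is supported on curves with at least $\ell-1$ components of genus $0$. On such a curve, a component of genus $2$ has valence at most
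\[m-(\ell-1)\leq22-m\leq10.\]
So \eqref{excess} is supported over $Z'$ in this case as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{ordinary} and excision, $\Mb_g\smallsetminus\nu(Z)$ has the CKgP, and
\begin{equation}\label{sum}
A^*(\Mb_g)=R^*(\Mb_g)+\nu_*A^*(Z).
\end{equation}
Apply the CKgP to the restriction of the diagonal to $\Mb_g\times(\Mb_g\smallsetminus\nu(Z))$. We obtain a correspondence $\gamma$ from $\Mb_g$ to $Z$ such that $\mathrm{id}\equiv\nu_*\circ\gamma$ modulo decomposable correspondences. Transposing gives $\mathrm{id}\equiv\gamma^t\circ\nu^*$. Composing the two and using Lemma \ref{pairing}, we find
\[\mathrm{id}\equiv\gamma^t\circ(\nu^*\circ\nu_*)\circ\gamma\equiv0.\]
So the diagonal of $\Mb_g$ has the form $\sum\alpha_i\times\beta_i$. Every class $x$, in Chow or in cohomology, then equals $\sum\deg(x\alpha_i)\beta_i$. Hence, the cycle class map is an isomorphism.

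By \eqref{sum}, it remains to show that algebraic classes on $\Mb_\Gamma$ are tautological in cohomology when $\Gamma$ is special. One factor of $\Mb_\Gamma$ is $\Mb_{2,m}$ with $m\leq14$. The others are among $\Mb_{0,3}$, $\Mb_{0,4}$, $\Mb_{1,1}$, and $\Mb_{1,2}$, whose cohomology is tautological. Petersen \cite{P2} proved that the even cohomology of $\Mb_{2,m}$ is tautological for $m<20$. The K\"unneth formula completes the proof.
\end{proof}

\section{Products of Elliptic Curves in $\A_2$}\label{gysin}

\subsection{Twisted coefficients}
On $\A_g$, and on any stack over it, let $V$ be the local system given by $H^1$ of the universal abelian variety. Let $\theta\in V\otimes V$ be the symplectic form. A \emph{coefficient system} is a direct sum of summands of tensor powers of $V$. We use complex coefficients, suppress Tate twists, and identify $V$ with its dual.

Let $S$ be smooth and let $L$ be a coefficient system of weight $w$. Then $H^j(S,L)$ is a sum of summands of the cohomology of powers of the abelian scheme. It has a mixed Hodge structure with weights at least $j+w$. We call a class \emph{balanced} if it lies in the part of weight $j+w$ and has type $(p,p)$. The following facts are consequences of \cite{Del}.
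\begin{itemize}
\item Balanced classes are preserved by cup products, pullbacks, proper push forwards, and maps of coefficient systems.
\item A balanced class on an open substack extends to a balanced class.
\item A balanced class vanishing off a divisor is the push forward of a balanced class from a resolution of that divisor.
\end{itemize}

We also need two computations. The group $H^j(\A_1,L)$ vanishes for $j\geq2$. By Eichler--Shimura,
\begin{equation}\label{ES}
\text{the lowest weight part of $H^1(\A_1,\Sym^kV)$ has types $(k+1,0)$ and $(0,k+1)$.}
\end{equation}
This part is the image of $H^1_c$, and it is spanned by the cusp forms of weight $k+2$ and their conjugates. Next, by Petersen \cite[Theorem 2.1]{P1} and Poincar\'e duality,
\begin{equation}\label{Pet}
\text{for $j\leq2$, every class in $H^j(\A_2,L)$ is balanced.}
\end{equation}

\subsection{A Gysin map}
Fix $b\geq0$ and set $a=b+10$. On $\A_2$, let $V_{a,b}$ be the quotient of $V^{\otimes(10+2b)}$ dual to the span of the tensors $v^{\otimes10}\otimes(v\wedge w)^{\otimes b}$ with $\langle v,w\rangle=0$. It is irreducible of highest weight $(a,b)$.

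Let $\mu:\A_1\times\A_1\to\A_2$ be the product map. Write $\mu^*V=V_1\oplus V_2$ and $\theta=\theta_1+\theta_2$, and define
\[\varphi:\Sym^{10}V_1\to\mu^*V_{a,b},\qquad v^{10}\mapsto v^{\otimes10}\otimes\theta_1^{\otimes b}.\]
We use coordinates $\left(\begin{smallmatrix}\tau_1&z\\z&\tau_2\end{smallmatrix}\right)$ on the Siegel upper half space, and write $X,Y$ for the standard frame of the Hodge bundle $\ee$. Let $f$ be the normalized cusp form of weight $12$. The form $\omega=f(\tau_1)\,d\tau_1\otimes X^{10}$ defines a class in $H^1(\A_1\times\A_1,\Sym^{10}V_1)$.

\begin{prop}\label{nonzero}
If $b\geq1$, then $\mu_*\varphi(\omega)\neq0$ in $H^3(\A_2,V_{a,b})$.
\end{prop}

The image $H$ of $\mu$ is a smooth divisor. Its preimage in the upper half space is the disjoint union of the translates of $\{z=0\}$. Set
\[\W=\Sym^{a+b+2}\ee\otimes(\det\ee)^{1-b}.\]
The proposition follows from the next two lemmas. The first uses one term of the dual BGG complex of \cite[Chapter VI]{FC}.

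\begin{lem}\label{form}
If $\mu_*\varphi(\omega)=0$, then there is a section $F$ of $\W(H)$ on $\A_2$ whose expansion along $z=0$ is
\begin{equation}\label{polar}
F=\frac{f(\tau_1)X^{a+2}Y^b\pm f(\tau_2)X^bY^{a+2}}{z}+O(1).
\end{equation}
\end{lem}
\begin{proof}
Let $\sigma$ exchange the two elliptic factors. The form $\eta=\varphi(\omega)+\sigma^*\varphi(\omega)$ gives a class in $H^1(H,V_{a,b})$ of Hodge filtration $a+1$, which is killed by the Gysin map. By strictness, it is the residue of a class in $H^2(\A_2\smallsetminus H,V_{a,b})$ of Hodge filtration $a+2$.

The Hodge filtrations are computed by logarithmic de Rham complexes on a normal crossings compactification, and the associated spectral sequences degenerate \cite{Sai}. So our class lifts to the hypercohomology of step $a+2$ of the filtered complex, and the residue of this lift is represented by $\eta$. Restrict to $\A_2$ and pass to the graded piece. In degrees $1$ and $2$, this is the $\O$-linear complex
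\begin{equation}\label{higgs}
\Omega^1(\log H)\otimes\gr^{a+1}V_{a,b}\to\Omega^2(\log H)\otimes\gr^aV_{a,b}.
\end{equation}

We have $\gr V=\ee\oplus\ee^\vee$, $\Omega^1=\Sym^2\ee$, and $\Omega^2=\Sym^2\ee\otimes\det\ee$. Away from $H$, the map \eqref{higgs} is induced by a map of representations of $\GL_2$. The weights $(m_1,m_2)$ of $V_{a,b}$ satisfy $m_1\leq a$, and the highest weight of $\gr^aV_{a,b}$ is the extremal weight $(a,-b)$. Hence, there is a projection
\[\rho:\Omega^2\otimes\gr^aV_{a,b}\to\W\]
onto the constituent of highest weight $(a+3,1-b)$. It kills the image of \eqref{higgs}, whose source only has weights with $m_1\leq a+2$. Thus $\rho$ defines a map of complexes to $\W(H)[-2]$. The image of our class is a section of $\W(H)$ with polar part $\rho(\frac{dz}{z}\wedge\eta)$.

The vector $(dz\wedge d\tau_1)\otimes\varphi(X^{10})$ has weight $(13,1)$, so $\rho$ sends it to a constant multiple of $X^{a+2}Y^b$. We check that the constant is nonzero. On the constituent of highest weight $(a,-b)$, the map $\rho$ is multiplication of binary forms. So we need only see that $\varphi(X^{10})$ has a nonzero component in this constituent. Its dual is spanned by the tensors $v^{\otimes10}\otimes(v\wedge w)^{\otimes b}$ with $v\in\ee^\vee$, $w\in\ee$, and $v(w)=0$. In $\gr V$, the form $\theta_1$ is a multiple of $X\wedge X^\vee$. Hence, such a tensor pairs with $\varphi(X^{10})$ to a nonzero multiple of $v(X)^{10+b}X^\vee(w)^b$, which is not identically zero. Rescaling gives \eqref{polar}.
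\end{proof}

\begin{lem}\label{twelve}
If a section $F$ of $\W(H)$ satisfying \eqref{polar} exists, then $(a+2)(b+1)=12$.
\end{lem}
\begin{proof}
View $F$ as a function $F(\tau_1,z,\tau_2;X,Y)$, polynomial in $X$ and $Y$. Put $q=e^{2\pi i\tau_2}$. Igusa's cusp form $\chi_{10}$ has divisor $2H$. Its Fourier--Jacobi expansion begins with $\phi_{10,1}(\tau_1,z)q$, where $\phi_{10,1}$ vanishes only for $z\in\zz+\tau_1\zz$ \cite{EZ}. By the Koecher principle for $\chi_{10}F^2$, we have $F=O(|q|^{-1/2})$, locally uniformly for $z$ outside this lattice. Since $F$ is a single-valued function of $q$, it extends holomorphically to $q=0$ there.

Let $s(\tau_1,\tau_2)$ be the coefficient of $z^0X^{a+1}Y^{b+1}$ in $F$. We compute its value at $q=0$ in two ways.

First, let $\gamma\in\SL_2(\zz)$ have bottom row $(c,d)$, and put $J=c\tau_2+d$. Modularity of $F$ gives
\[F\Bigl(\tau_1-\frac{cz^2}{J},\frac zJ,\gamma\tau_2;\,X-\frac{czY}{J},\frac YJ\Bigr)=J^{1-b}F(\tau_1,z,\tau_2;X,Y).\]
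Comparing coefficients and using \eqref{polar}, we find
\[s(\tau_1,\gamma\tau_2)=J^2s(\tau_1,\tau_2)+(a+2)f(\tau_1)\,cJ.\]
The Eisenstein series $E_2=1-24q-\cdots$ satisfies $E_2(\gamma\tau_2)=J^2E_2(\tau_2)+\frac{12}{2\pi i}cJ$. There are no nonzero modular forms of weight $2$, so
\begin{equation}\label{first}
s=\frac{2\pi i\,(a+2)}{12}f(\tau_1)E_2(\tau_2).
\end{equation}

Second, fix $\tau_1$ and let $F_j(z)$ be the coefficient of $X^{a+b+2-j}Y^j$ in $F|_{q=0}$. These functions have period $1$, and their poles lie in $\zz+\tau_1\zz$. The identity
\[F(\tau_1,z+\tau_1,\tau_2+2z+\tau_1;X,X+Y)=F(\tau_1,z,\tau_2;X,Y)\]
gives $F_j(z)=\sum_{l\geq j}\binom ljF_l(z+\tau_1)$. By \eqref{polar}, only $F_b$ has a pole at $z=0$, with residue $f(\tau_1)$. It follows that $F_j$ is entire for $j>b$.

Suppose that $m>b$ and that $F_j=0$ for all $j>m$. Then $F_m$ is an entire elliptic function, hence a constant, and $F_{m-1}(z)-F_{m-1}(z+\tau_1)=mF_m$. Integrating around a period parallelogram gives
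\[mF_m=2\pi i\operatorname{Res}_{z=0}F_{m-1}.\]
By descending induction, $F_j=0$ for $j>b+1$, and
\[s|_{q=0}=F_{b+1}=\frac{2\pi i}{b+1}f(\tau_1).\]
Comparing with \eqref{first} proves the lemma.
\end{proof}

\section{The Bielliptic Locus in Genus at Least 14}\label{bsec}
Let $g\geq14$, and set $a=g-3$ and $b=g-13$. On $\A_3$, let $W$ be the quotient of $V^{\otimes2a}$ by all tensors obtained by inserting $\theta$ in two of the slots. By Weyl's construction of the representations of the symplectic group,
\begin{equation}\label{Weyl}
\text{$W$ has no constituent in common with $V^{\otimes s}$ for $s<2a$.}
\end{equation}

Let $\N$ be the stack of principally polarized abelian threefolds with an elliptic subgroup $E$ on which the polarization has degree $2$. It is smooth of dimension $4$ and finite over $\A_3$. The subgroup determines a symplectic summand of $V$ of rank $2$. Let $\theta_E$ be the corresponding component of $\theta$, and let
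\[N\in H^4(\A_3,W)\]
be the push forward of $\theta_E^{\otimes a}\in H^0(\N,W)$. This is a balanced class.

\subsection{Degeneration to genus $3$}
\begin{lem}\label{products}
Suppose $[\B_g]=0$ in $H^*(\M_g,\qq)$. Then the pullback of $N$ to $\M_3$ is a sum of terms, each obtained from a cup product of two balanced classes of degree at most $3$ by a map of coefficient systems.
\end{lem}
\begin{proof}
The universal Jacobian $\mathcal{J}$ has a unique class in $H^1(\mathcal{J},V)$ that restricts to the identity on fibers and vanishes on the zero section. Let $u\in H^1(\C,V)$ be $\frac14$ of its pullback along $p\mapsto\O(4p)\otimes\omega_C^\vee$. This class is balanced. By Leray--Hirsch, every class on $\C^n$ is uniquely of the form
\begin{equation}\label{LH}
\sum_m m\cdot x_m,\qquad x_m\in H^*(\M_3,V^{\otimes s(m)}).
\end{equation}
Here $m=m_1\cdots m_n$ with $m_i\in\{1,u_i,\psi_i\}$, the number of factors $u_i$ is $s(m)$, and the coefficients are contracted. The $x_m$ are balanced if the class is.

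Let $\Theta\in H^{2a}(\C^{2a},W)$ be the image of $u_1\otimes\dots\otimes u_{2a}$, and let $\pi$ denote projection to $\M_3$. Define
\[P:H^{2a+4}(\C^{2a})\to H^4(\M_3,W),\qquad P(x)=\pi_*(x\cdot\Theta).\]
Let $B\subset\C^{2a}$ be the closure of $\B_{3,2a}$. By the hypothesis and Lemma \ref{glue},
\begin{equation}\label{relation}
c[B]+h=\sum_D D\cdot x_D,
\end{equation}
where $c>0$, $D$ runs over the $\psi_i$ and the $\Delta_{ij}$, and each $x_D$ is balanced of degree $2a+2$. On each component of $h$, the curve is hyperelliptic and some pair $p_{2j-1},p_{2j}$ is conjugate. We apply $P$ to the three parts of \eqref{relation}.

For a bielliptic involution $\iota$, the fiber integral of $u\otimes\iota^*u$ is $\pm(\theta_E-(\theta-\theta_E))$. So $P([B])$ is a nonzero multiple of the push forward of $\theta_E^{\otimes a}$ from the stack of pairs $(C,\iota)$. This stack is irreducible of dimension $4$, and it is the support of $\M_3\times_{\A_3}\N$. Therefore, $P([B])$ is a nonzero multiple of the pullback of $N$.

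Next, we show $P(h)=0$. On a conjugate pair, $u_{2j}=-u_{2j-1}$. So it suffices to show that $u\otimes u$ vanishes in $H^2$ of the universal hyperelliptic curve with coefficients in $V^{\otimes2}/\theta$. Expand it as in \eqref{LH}. The coefficient of $\psi$ is a multiple of $\theta$, hence zero. The coefficient of $u$ is zero because the hyperelliptic involution acts by $-1$ on odd tensor powers of $V$. The remaining coefficient is zero because $u$ vanishes on the Weierstrass divisor, which is finite \'etale over the base.

Finally, expand $x_D$ as in \eqref{LH}. Then $P(Dx_D)$ is a sum of contractions of products of classes
\[x_m\in H^j(\M_3,V^{\otimes s(m)})\qquad\text{and}\qquad\pi_*(Dm\Theta)\in H^{4-j}(\M_3,V^{\otimes s(m)}\otimes W).\]
The terms with $1\leq j\leq3$ have the required form. If $j=4$, then $s(m)\leq\deg m=2a-2$, so the second factor vanishes by \eqref{Weyl}.

If $j=0$, then $x_m$ is an invariant tensor. The second factor comes from a product of classes $\pi_*(\psi^ku^{\otimes l})\in H^{2k+l-2}(\M_3,V^{\otimes l})$. Those of degree $0$ are invariant tensors, and those of degree $d>0$ have $l\leq3d$. So this term is the image of a class with coefficients in $V^{\otimes s}$ for some $s\leq12<2a$. It too vanishes by \eqref{Weyl}.
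\end{proof}

\subsection{Curves with an elliptic tail}
On a product whose first factor is $\M_{1,1}=\A_1$, the K\"unneth formula splits each class with twisted coefficients into two parts, of degree $0$ and $1$ in that factor. We call the second the \emph{odd part}. Let $N'$ be the odd part of the pullback of $N$ to $\A_1\times\A_2$.

\begin{lem}\label{noodd}
A balanced class of degree at most $3$ on $\M_{1,1}\times\M_{2,1}^{\ct}$ has no odd part.
\end{lem}
\begin{proof}
By \eqref{ES}, it suffices to show that the lowest weight part of $H^j(\M_{2,1}^{\ct},L)$ is balanced for $j\leq2$ and all $L$. This holds for the open substack $\M_2\subset\A_2$ by \eqref{Pet}, and then for $\M_{2,1}$ by Leray--Hirsch. The boundary divisor of $\M_{2,1}^{\ct}$ contributes only push forwards of classes of degree $0$. These are tensors invariant under $\SL_2\times\SL_2$, so they are balanced.
\end{proof}

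\begin{lem}\label{vanish}
If $[\B_g]=0$ in $H^*(\M_g,\qq)$, then $N'=0$.
\end{lem}
\begin{proof}
Consider the gluing maps and the forgetful map
\begin{align*}
i&:\M_{1,1}\times\M_{2,1}^{\ct}\to\M_3^{\ct},\\
j&:\M_{1,1}\times\M_{1,2}^{\ct}\times\M_{1,1}\to\M_{1,1}\times\M_{2,1}^{\ct},\\
p&:\M_{1,1}\times\M_{1,2}^{\ct}\times\M_{1,1}\to\A_1\times\A_1\times\A_1.
\end{align*}
Extend the factors in Lemma \ref{products} to balanced classes on $\M_3^{\ct}$. The pullback of $N$ to $\M_3^{\ct}$ is then a sum of such products and a class $i_*y$, with $y$ balanced of degree $2$. By Lemma \ref{noodd}, neither $y$ nor the pullback of a product under $i$ has an odd part. So the pullback of $N'$ to $\M_{1,1}\times\M_{2,1}^{\ct}$ is the odd part of
\[i^*i_*y=c_1(N_i)\,y+j_*r^*j^*y.\]
Here $N_i$ is the normal bundle of $i$, and $r$ reverses the chain of three elliptic curves.

The first term has no odd part. The class $r^*j^*y$ has degree $0$ in the last factor, so its odd part has degrees $(1,1,0)$. Now $\M_{1,2}^{\ct}$ is the universal elliptic curve, so
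\[H^1(\M_{1,2}^{\ct},L)=H^1(\A_1,L)\oplus H^0(\A_1,V\otimes L).\]
The second summand is balanced. By \eqref{ES}, it cannot contribute to the odd part of a balanced class. We conclude that the pullback of $N'$ equals $j_*p^*y'$ for a class $y'$ on $\A_1^3$ of degrees $(1,1,0)$.

Apply $p_*j^*$ to this equality. The pullback of $N'$ is sent to zero, because the map from the source of $j$ to $\A_1\times\A_2$ factors through $p$. On the other side, the normal bundle of $j$ has degree $-1$ on the fibers of $p$. The image of $j$ crosses itself where three elliptic tails are attached to a rational curve. This locus is a section of $p$, and the two branches there differ by the exchange $\sigma$ of the last two elliptic curves. Hence,
\[0=p_*j^*j_*p^*y'=-y'+\sigma^*y'.\]
As $\sigma^*y'$ has degrees $(1,0,1)$, we get $y'=0$. Pullback along the proper surjection $\M_{2,1}^{\ct}\to\A_2$ is injective, so $N'=0$.
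\end{proof}

\begin{proof}[Proof of Theorem \ref{biell}]
By Lemma \ref{vanish}, it suffices to show that $N'\neq0$. A point of $(\A_1\times\A_2)\times_{\A_3}\N$ is an elliptic subgroup $E\subset E_0\times A$ of degree $2$. This degree is the sum of the degrees of the projections to $E_0$ and $A$. The subgroup $E_0$ has degree $1$, so the possible pairs of degrees are $(0,2)$ and $(1,1)$. They define open and closed parts of the fiber product.

The first part is $\A_1\times\N'$, where $\N'$ parametrizes subgroups $E\subset A$. Its contribution to the pullback of $N$ is the push forward of $\theta_E^{\otimes a}$ times an excess class in $H^2(\A_1\times\N',\qq)$. Both classes are pulled back from $\N'$, so this contribution has no odd part.

On the second part, $E\to E_0$ is an isomorphism and $A\cong E\times E'$. Thus it is supported on $\A_1\times\A_1$, which maps to $\A_1\times\A_2$ by $(1\times\mu)\circ(\delta\times1)$, where $\delta$ is the diagonal of $\A_1$. It has the expected dimension, so it occurs with positive multiplicity.

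Write $V=V_0\oplus V'$ on $\A_1\times\A_2$. Consider the projection
\[V^{\otimes2a}\to(V_0\otimes V')^{\otimes10}\otimes V'^{\otimes2b}\to\Sym^{10}V_0\otimes V_{a,b}.\]
It kills every insertion of $\theta$, so it factors through $W$. On the second part, $V'=V_1\oplus V_2$ with $V_0\cong V_1$, and $E$ corresponds to the diagonal in $V_0\oplus V_1$. So $\theta_E$ has component $\frac12\theta_1$ in $V'\otimes V'$. Its component in $V_0\otimes V'$ is also $\frac12\theta_1$, after identifying $V_0$ with $V_1$. Hence, $\theta_E^{\otimes a}$ projects to a nonzero multiple of $(1\otimes\varphi)(\epsilon)$, where $\epsilon\in\Sym^{10}V_0\otimes\Sym^{10}V_1$ is the identity tensor. The projection of $N'$ is therefore a nonzero multiple of
\[(1\otimes\mu_*\varphi)(\delta_*\epsilon)\in H^1(\A_1,\Sym^{10}V)\otimes H^3(\A_2,V_{a,b}).\]
As a correspondence, $\delta_*\epsilon$ is the natural map $H^1_c(\A_1,\Sym^{10}V)\to H^1(\A_1,\Sym^{10}V)$. Its image contains $\omega$. Since $b\geq1$, Proposition \ref{nonzero} shows that $N'\neq0$.
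\end{proof}

\end{document}
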